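\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem*{quoted}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\inv}{^{-1}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Opp}{\operatorname{Opp}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{High transitivity for groups acting on CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a torsion-free group acting geometrically on an irreducible, geodesically complete CAT(0) space is either cyclic or highly transitive. This covers the torsion-free cocompact lattices of all exotic Euclidean buildings, among which are finitely presented simple Kazhdan groups. We also determine which fundamental groups of finite non-positively curved $2$-complexes are highly transitive. The proofs combine the recent rank rigidity theorem with a criterion for high transitivity in terms of opposition at infinity.
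\end{abstract}

\section{Introduction}

The \textbf{transitivity degree} $\td(\Gamma)$ of a countably infinite group $\Gamma$ is the supremum of the integers $k$ such that $\Gamma$ has a faithful $k$-transitive action. The group is \textbf{highly transitive} if a single faithful action is $k$-transitive for every $k$.

Two general theorems produce such actions from negative curvature. Hull and Osin \cite{HO} proved that a countable acylindrically hyperbolic group without non-trivial finite normal subgroups is highly transitive. Fima, Le Ma\^itre, Moon and Stalder \cite{FLMS} proved that a countable group with a faithful minimal action of general type on a tree is highly transitive exactly when it acts topologically freely on the boundary. In this paper we pass from negative to non-positive curvature.

\subsection{Highly transitive CAT(0) groups}

All CAT(0) spaces are assumed to be proper. Such a space is \textbf{geodesically complete} if every segment extends to a line, and \textbf{irreducible} if it is not a non-trivial metric product. An isometric action is \textbf{geometric} if it is properly discontinuous and cocompact. Our main result is the following.

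\begin{thmi}\label{ThmMain}
Let $\Gamma$ be a torsion-free group acting geometrically on an irreducible, geodesically complete CAT(0) space. Then $\Gamma$ is cyclic or highly transitive.
\end{thmi}

With torsion the conclusion can fail, even when there is no non-trivial finite normal subgroup; see Section~\ref{SecTorsion}.

\subsection{Obstructions and a characterization}

A \textbf{mixed identity} of $\Gamma$ is a non-trivial element of $\Gamma*\langle x\rangle$ which becomes trivial whenever $x$ is replaced by an element of $\Gamma$. A group with no mixed identity is called \textbf{MIF}. If an infinite group has a mixed identity and contains no infinite alternating group, then it is not highly transitive \cite[Section 5]{HO}, and its transitivity degree is in fact finite \cite[Proposition A.1]{LBMB}.

Commuting normal subgroups give mixed identities, and they can occur when the space is a product. In the following situation there is no other obstruction.

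\begin{thmi}\label{ThmChar}
Let $\Gamma$ be a non-trivial torsion-free group acting geometrically on a geodesically complete CAT(0) space $X$. Suppose that $X$ is irreducible, or that all its irreducible factors are Gromov hyperbolic. Then the following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $\td(\Gamma)=\infty$;
\item $\Gamma$ is highly transitive;
\item $\Gamma$ is MIF;
\item no finite index subgroup of $\Gamma$ has two non-trivial normal subgroups, possibly equal, which commute.
\end{enumerate}
\end{thmi}

The hypothesis on the factors holds whenever $X$ has no $3$-dimensional flat. As a consequence, the theorem applies to every non-trivial fundamental group of a finite non-positively curved piecewise Euclidean $2$-complex (Section~\ref{SecComplexes}).

\subsection{The case of higher rank}

The theorem of Hull and Osin applies to the groups containing a rank one isometry, that is, one with an axis bounding no flat half-plane. The remaining spaces are described by the recent solution of the rank rigidity conjecture for geometric actions.

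\begin{quoted}[Rank rigidity, \cite{RR}]
Let an infinite group $\Gamma$ act geometrically on a geodesically complete CAT(0) space $X$. If $\Gamma$ contains no rank one isometry, then $X$ is a non-trivial product, or a symmetric space or Euclidean building of rank at least $2$.
\end{quoted}

For these spaces we need a criterion which does not rely on hyperbolicity. Two points of the visual boundary $\partial X$ are \textbf{opposite} if their Tits angle is $\pi$. They are \textbf{dual} for a group $\Gamma$ if they are the limits of $g_no$ and $g_n\inv o$, for some sequence $(g_n)$ in $\Gamma$ and some $o\in X$. As in \cite{FLMS}, an action on a set is \textbf{highly faithful} if, given finitely many non-trivial elements, infinitely many points are moved by all of them.

\begin{thmi}\label{ThmCriterion}
Let a countable group $\Gamma$ act isometrically on a CAT(0) space $X$, and let $Z\subseteq\partial X$ be non-empty, closed and invariant. Assume that:
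\begin{enumerate}[label=(\alph*)]
\item the Tits angle takes finitely many values on $Z\times Z$;
\item any two points of $Z$ are dual;
\item any two points of $Z$ have a common opposite in $Z$;
\item for every $f\in\Gamma\setminus\{1\}$, the points $\xi\in Z$ which are opposite to $f\xi$ are dense in $Z$.
\end{enumerate}
Then $\Gamma$ has a highly transitive and highly faithful action whose point stabilizers are free groups.
\end{thmi}

The action on $X$ need not be discrete. When $Z$ is the boundary of a tree, opposite means distinct, and (d) is topological freeness. So Theorem~\ref{ThmCriterion} contains the case of locally finite trees of \cite[Theorem A]{FLMS}. In higher rank we apply it to the set of directions of long roots.

\begin{thmi}\label{ThmLattices}
Let $X$ be an irreducible symmetric space of non-compact type, or an irreducible, thick, locally finite Euclidean building, of rank at least $2$. Every torsion-free group acting geometrically on $X$ has a highly transitive and highly faithful action whose point stabilizers are free groups.
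\end{thmi}

In type $\tilde A_2$, neither torsion-freeness nor discreteness is needed.

\begin{cori}\label{CorA2}
Let $X$ be a thick locally finite building of type $\tilde A_2$. Every countable group of isometries of $X$ which contains a cocompact lattice is highly transitive.
\end{cori}

Rank rigidity is used only for Theorems~\ref{ThmMain} and~\ref{ThmChar}.

\subsection{Comparison with earlier results}

Besides \cite{HO} and \cite{FLMS}, the closest result on high transitivity is that of Gelander, Glasner and So\u{\i}fer \cite{GGS} for subgroups of $\mathrm{SL}_2$ over a local field. All three use an action on a hyperbolic space. Lattices of exotic buildings need not be linear either: those of exotic $\tilde A_2$-buildings have no linear representation with infinite image \cite{BCL}, and some exotic $\tilde C_2$-lattices are simple \cite{TW,LW}. To our knowledge, no exotic lattice was known to be highly transitive.

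For torsion-free groups, MIF is a consequence of high transitivity, and it has been studied in wider settings. Rybak \cite{Ry} characterizes it for groups with an action of general type on a hyperbolic space which is faithful on the limit set. Le Bars, Leibtag and Vigdorovich \cite{LLV} relate opposition to MIF and to selflessness for groups acting on exotic buildings.

Condition (d) is a local form of non-\emph{domesticity}, in the sense of Parkinson, Temmermans and Van Maldeghem \cite{PTV,PV}. Proposition~\ref{PropMidpoint} below is modelled on their results on the fixed points of domestic automorphisms of generalized polygons.

\subsection{About the proofs}

We construct a point stabilizer as an increasing union of finitely generated subgroups $H$, as is done in \cite{Hi,HO,GGS}. To send the cosets $Ha_1,\dots,Ha_k$ to $Hb_1,\dots,Hb_k$, one adjoins the elements $a_igb_i\inv$ for a suitable $g$. The new subgroup is controlled by ping-pong at infinity, in the spirit of \cite{MS,Be,DKL}.

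Two difficulties appear in higher rank. First, the new attracting points have to be opposite to the whole limit set of $H$, and lying outside this set is not enough. We keep the growth of $H$ below a fixed threshold, and use a probabilistic argument to show that such points are dense.

Second, an isometry of infinite order may send no chamber at infinity to an opposite one, so the set $Z$ has to be chosen with care. We show that if (d) fails for the long root directions, then an open set of these lies within distance $\pi/3$ of the fixed points of $f$. A hyperbolic isometry has too few fixed points for this.

\subsection{Organization of the paper}

Section~\ref{SecPrelim} contains preliminaries. Section~\ref{SecSchottky} introduces the subgroups used in the induction, and Section~\ref{SecCriterion} proves Theorem~\ref{ThmCriterion}. Section~\ref{SecOpposition} establishes condition (d) in higher rank. Theorems~\ref{ThmMain}, \ref{ThmChar} and~\ref{ThmLattices} are proved in Section~\ref{SecProofs}. Section~\ref{SecExamples} gives examples and proves Corollary~\ref{CorA2}, and Section~\ref{SecTorsion} discusses the hypotheses.

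\section{Preliminaries}\label{SecPrelim}

\subsection{CAT(0) spaces and their boundaries}

We refer to \cite{BH} for background. Let $X$ be a CAT(0) space with base point $o$. We write $|x|=d(o,x)$ for a point $x$, and $|g|=|go|$ for an isometry $g$.

The boundary $\partial X$ carries the cone topology, which is compact and metrizable. In Sections~\ref{SecSchottky} and~\ref{SecCriterion}, diameters and neighbourhoods refer to a fixed compatible metric. The Tits angle $\angle$ is another metric on $\partial X$. It takes values in $[0,\pi]$ and is lower semicontinuous for the cone topology. Two subsets of $\partial X$ are called opposite if each point of one is opposite to each point of the other.

Let $b_\xi$ be the Busemann function of $\xi\in\partial X$ which vanishes at $o$. It is convex and $1$-Lipschitz, and $b_\xi(x)$ is continuous in $(\xi,x)$. If $\omega(t)$ is the ray from $o$ to $\omega\in\partial X$, then $b_\xi(\omega(t))/t$ tends to $-\cos\angle(\xi,\omega)$; see \cite[Section 3]{KLM}. Put
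\[
\sigma(g,\xi)=b_\xi(g\inv o).
\]
Then $|\sigma(g,\xi)|\le|g|$, and the identity $b_{g\xi}(gx)=b_\xi(x)-b_\xi(g\inv o)$ gives
\begin{equation}\label{EqCocycle}
\sigma(gh,\xi)=\sigma(g,h\xi)+\sigma(h,\xi),\qquad b_{g\xi}(go)=-\sigma(g,\xi).
\end{equation}

\begin{lemma}\label{LemSlope}
If $y_n\in X$ tends to $\omega\in\partial X$ and $\xi_n\to\xi$ in $\partial X$, then
\[
\liminf b_{\xi_n}(y_n)/|y_n|\ge-\cos\angle(\xi,\omega).
\]
\end{lemma}

\begin{proof}
Fix $t>0$. For large $n$, let $y_n(t)$ be the point of $[o,y_n]$ at distance $t$ from $o$. By convexity, $b_{\xi_n}(y_n)/|y_n|\ge b_{\xi_n}(y_n(t))/t$, and the right side tends to $b_\xi(\omega(t))/t$. Now let $t\to\infty$.
\end{proof}

The next lemma is a form of $\pi$-convergence \cite{PS}.

\begin{lemma}\label{LemContract}
Suppose that $g_no\to\xi_+$ and $g_n\inv o\to\xi_-$, where $\xi_\pm\in\partial X$. Let $Q\subseteq\partial X$ be compact and opposite to $\xi_-$. Then $\sigma(g_n,\xi)/|g_n|\to1$ and $g_n\xi\to\xi_+$, uniformly for $\xi\in Q$.
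\end{lemma}

\begin{proof}
It suffices to consider a subsequence along which $\xi_n\to\xi$ in $Q$ and $g_n\xi_n\to\zeta$. Lemma~\ref{LemSlope} for $y_n=g_n\inv o$ gives $\sigma(g_n,\xi_n)/|g_n|\to1$. By \eqref{EqCocycle}, $b_{g_n\xi_n}(g_no)/|g_n|\to-1$. The same lemma for $y_n=g_no$ then gives $\angle(\zeta,\xi_+)=0$.
\end{proof}

\begin{lemma}\label{LemSum}
Let $Q,Q'\subseteq\partial X$ be opposite compact sets and let $\varepsilon>0$. There is a constant $C$ such that $b_\xi(y)+b_\eta(y)\ge-\varepsilon|y|-C$ for all $\xi\in Q$, $\eta\in Q'$ and $y\in X$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(\xi_n,\eta_n,y_n)$ for $C=n$. Necessarily $|y_n|\to\infty$, so we may assume that they converge to some $(\xi,\eta,\omega)$ with $\omega\in\partial X$. Lemma~\ref{LemSlope} gives $\cos\angle(\xi,\omega)+\cos\angle(\eta,\omega)\ge\varepsilon$. This is impossible, since the two angles add up to at least $\pi$.
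\end{proof}

\begin{lemma}\label{LemDual}
Let $\Gamma$ act isometrically on $X$, and let $Z\subseteq\partial X$ be closed and invariant. Suppose that for all $\xi,\zeta\in Z$, some point of $Z$ is dual to $\xi$ and opposite to a point of $\Gamma\zeta$. Then $\Gamma$ acts minimally on $Z$, and any two points of $Z$ are dual.
\end{lemma}

\begin{proof}
Lemma~\ref{LemContract} gives $\xi\in\overline{\Gamma\zeta}$, so the action is minimal. The points of $Z$ dual to $\xi$ form a non-empty closed invariant set, which must be $Z$.
\end{proof}

\subsection{Buildings at infinity}\label{SecBuildings}

By a \textbf{higher rank space} we mean a space $X$ as in Theorem~\ref{ThmLattices}. We use the following standard facts; see \cite{AB,KL}.

With the metric $\angle$, the boundary is a thick irreducible spherical building. Points at distance less than $\pi$ are joined by a unique geodesic, and a local geodesic of length at most $\pi$ is a geodesic. The points of a given type form a compact set in the cone topology. Chambers are topologized by the convergence of their points of each type. No chamber is isolated among the chambers containing one of its panels.

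The Weyl group comes from a reduced irreducible root system $\Phi$. For a symmetric space we take the indivisible restricted roots, and for a building we take the system defining its affine Weyl group. The points of $\partial X$ having the type of the highest root will be called \textbf{root points}. They meet each apartment in the directions of the long roots, and every isometry of $X$ permutes them.

We also need two deeper results.
\begin{enumerate}[label=(F\arabic*)]
\item\label{FFlats} If $\Gamma$ acts geometrically on $X$, then the maximal flats on which a subgroup of $\Gamma$ acts cocompactly are dense in the space of maximal flats (\cite[Lemma 8.3]{Mo}, \cite[Theorem 8.9]{BB}).
\item\label{FAlg} If the rank is at least $3$, then $X$ is the symmetric space or Bruhat--Tits building of a connected semisimple group $\mathbf G$ over a local field $\K$, and $\partial X$ is the spherical building of $\mathbf G$ over $\K$. For buildings this is the classification of Bruhat and Tits; see \cite[Chapter 28]{We}.
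\end{enumerate}

\section{Schottky systems}\label{SecSchottky}

In this section and the next, $\Gamma$, $X$ and $Z$ satisfy the hypotheses of Theorem~\ref{ThmCriterion}. By (a) and lower semicontinuity, opposition is an open relation on $Z$. We write $\Opp(\xi)$ for the set of points of $Z$ opposite to $\xi$.

\subsection{Shadows and a test family}

Fix $\delta\in(0,1/3)$ such that $2\arccos(1-3\delta)$ is smaller than every positive value of $\angle$ on $Z\times Z$. The \textbf{shadow} of $y\in X$ is
\[
\Sh(y)=\{\xi\in Z: b_\xi(y)\le-(1-3\delta)|y|\}.
\]

\begin{lemma}\label{LemShadow}
The diameter of $\Sh(y)$ tends to $0$ as $|y|\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $y_n\to\omega\in\partial X$, and that $\xi_n,\xi_n'\in\Sh(y_n)$ tend to $\xi,\xi'$. By Lemma~\ref{LemSlope}, both limits make an angle at most $\arccos(1-3\delta)$ with $\omega$. Hence $\xi=\xi'$.
\end{proof}

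\begin{lemma}\label{LemTest}
There are a non-empty compact set $V\subseteq Z$, elements $\gamma_1,\dots,\gamma_r\in\Gamma$ and $\varepsilon_0>0$ such that:
\begin{enumerate}[label=(\arabic*)]
\item every non-empty open subset of $Z$ contains a translate of $V$;
\item $\gamma_iV\subseteq V$ for all $i$;
\item every subset of $Z$ of diameter less than $\varepsilon_0$ is opposite to some $\gamma_iV$.
\end{enumerate}
In particular, $\Opp(\eta)$ is dense in $Z$ for every $\eta\in Z$.
\end{lemma}

\begin{proof}
Fix $\xi_0\in Z$. By (c), each point of $Z$ is opposite to a point of $\Opp(\xi_0)$. By compactness there are an open cover $O_1,\dots,O_r$ of $Z$ and non-empty open sets $W_i$, with $W_i$ opposite to $O_i$ and $\overline{W_i}\subseteq\Opp(\xi_0)$. Put $V=\bigcup_i\overline{W_i}$. Then (1) follows from (b) and Lemma~\ref{LemContract}. Choose $\gamma_i$ with $\gamma_iV\subseteq W_i$, and let $\varepsilon_0$ be a Lebesgue number of the cover.

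Finally, (2) and (3) applied to $\{g\inv\eta\}$ show that $\Opp(\eta)$ meets every translate $gV$.
\end{proof}

We fix these data, and put
\[
L=1+\max_i|\gamma_i|,\qquad \kappa=\frac{\delta}{2Lr}.
\]

\subsection{Definition and dynamics}

An \textbf{alphabet} is a finite set $S$ with a fixed-point-free involution $s\mapsto s\inv$, together with a map $S\to\Gamma$ compatible with inversion. We use the same symbol for a word and for the element it represents. For a word $h=s_1\cdots s_n$ we put $\|h\|=\sum_i|s_i|$, so that $|h|\le\|h\|$.

\begin{definition}
A \textbf{Schottky system} is an alphabet $S$ with non-empty compact sets $K_s\subseteq Z$, for $s\in S$, such that:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $K_s=\bigcup_{t\ne s\inv}sK_t$ for all $s\in S$;
\item\label{S2} there are $\lambda\in(1-\delta,1]$ and $C\ge0$ such that $\sigma(h,\xi)\ge\lambda\|h\|-C$ whenever $t\in S$, the word $ht$ is reduced and $\xi\in K_t$;
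\item\label{S3} $\sum_{s\in S}e^{-\kappa|s|}<1$.
\end{enumerate}
Its \textbf{limit set} is $K=\bigcup_sK_s$. Its \textbf{free set} $\Omega$ is the open set of points of $Z$ which are opposite to $K$.
\end{definition}

The empty alphabet is a Schottky system, with $\Omega=Z$.

\begin{remark}\label{RemInclusion}
In \ref{S1} it is enough to have $sK_t\subseteq K_s$ for $t\ne s\inv$. Indeed, put $K_s^0=K_s$ and $K_s^{n+1}=\bigcup_{t\neq s\inv}sK_t^n$. These compact sets decrease with $n$, and their intersections satisfy \ref{S1} and \ref{S2}.
\end{remark}

By \ref{S3}, every letter has $|s|>0$. By \ref{S2}, every reduced word satisfies
\begin{equation}\label{EqLength}
|h|\ge\lambda\|h\|-C.
\end{equation}
Applying this to the powers of a cyclically reduced word, we see that no non-empty reduced word is trivial in $\Gamma$. So $\langle S\rangle$ is free, with a basis made of one letter from each pair $\{s,s\inv\}$.

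\begin{lemma}\label{LemDynamics}
Let $Q$ be a compact subset of the free set of a Schottky system.
\begin{enumerate}[label=(\arabic*)]
\item For every $\varepsilon>0$ and every sufficiently long reduced word $h$, the set $hQ$ lies in the $\varepsilon$-neighbourhood of $K_s$, where $s$ is the first letter of $h$.
\item There are $\lambda'\in(1-\delta,1)$ and $C'\ge0$ such that $\sigma(h,h'\xi)\ge\lambda'\|h\|-C'$ whenever $hh'$ is reduced and $\xi\in Q$. Here $h$ and $h'$ may be empty.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S\neq\emptyset$.

(1) Choose $t$ such that $h\inv t$ is reduced, and take $\zeta\in K_t$. The point $\eta=h\inv\zeta$ lies in $K$, and
\[
b_\eta(h\inv o)=-\sigma(h\inv,\zeta)\le-\lambda\|h\|+C.
\]
Apply Lemma~\ref{LemSum} to $Q$, $K$ and $\delta$. It gives a constant $C_1$ such that $\sigma(h,\xi)\ge(1-2\delta)\|h\|-C_1$ for all $\xi\in Q$. So if $h$ is long, then $hQ\subseteq\Sh(ho)$ by \eqref{EqCocycle}. By \ref{S2}, this shadow also contains the subset $hK_{t'}$ of $K_s$, for any $t'$ with $ht'$ reduced. We conclude with \eqref{EqLength} and Lemma~\ref{LemShadow}.

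(2) Take $1-\delta<\lambda'<\lambda$. Choose $N$ such that $\lambda\|w\|-C>\lambda'\|w\|$ for all words $w$ with $N$ letters. By continuity there is $\varepsilon>0$ such that $\sigma(w,\cdot)\ge\lambda'\|w\|$ on the $\varepsilon$-neighbourhood of $K_t$, whenever $w$ has $N$ letters and $wt$ is reduced. Choose $N'\ge1$ such that (1) holds for this $\varepsilon$ and all words with at least $N'$ letters.

Write $h=w_1\cdots w_mw$, where each $w_j$ has $N$ letters, and $w$ has fewer than $N+N'$ letters and at least $N'$ if $m>0$. The cocycle identity gives
\[
\sigma(h,h'\xi)\ge\lambda'\sum_j\|w_j\|-\|w\|\ge\lambda'\|h\|-2\|w\|,
\]
and $\|w\|$ is bounded.
\end{proof}

\subsection{Density of the free set}

\begin{proposition}\label{PropDense}
The free set of a Schottky system is dense in $Z$.
\end{proposition}

\begin{proof}
Let $W\subseteq Z$ be non-empty and open, and choose $g\in\Gamma$ with $gV\subseteq W$. Let $i_1,i_2,\dots$ be independent and uniformly distributed in $\{1,\dots,r\}$, and put $w_n=g\gamma_{i_1}\cdots\gamma_{i_n}$. The compact sets $w_nV$ decrease, so their intersection $E$ is a non-empty subset of $W$. We show that $E$ is opposite to $K$ for some choice of the indices.

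Let $N$ be large. By \ref{S1}, $K$ is the union of the sets $hK_t$, where $h$ has $N$ letters and $ht$ is reduced. Fix one of these sets. By \ref{S2}, its points $\eta$ satisfy $b_\eta(ho)\le-(1-\delta)\|h\|$. If $0\le n\le\delta\|h\|/(2L)$, then $|w_n|\le|g|+nL\le\delta\|h\|$. For the point $y=w_n\inv ho$ we obtain
\[
b_{w_n\inv\eta}(y)=b_\eta(ho)-b_\eta(w_no)\le-(1-2\delta)\|h\|,
\]
and therefore $(1-2\delta)\|h\|\le|y|\le(1+\delta)\|h\|$. Since $1-2\delta\ge(1-3\delta)(1+\delta)$, the set $w_n\inv hK_t$ lies in $\Sh(y)$. By Lemma~\ref{LemShadow}, its diameter is less than $\varepsilon_0$ once $N$ is large, uniformly in $h$, $t$ and $w_n$.

Lemma~\ref{LemTest} now shows that, conditionally on $i_1,\dots,i_n$, the set $w_{n+1}V$ is opposite to $hK_t$ with probability at least $1/r$. The probability that this fails for all $n$ in the above range is at most
\[
(1-1/r)^{\delta\|h\|/(2L)}\le e^{-\kappa\|h\|}.
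\]
The sum of these bounds over all $(h,t)$ is at most $\#S\cdot\big(\sum_se^{-\kappa|s|}\big)^N$. By \ref{S3}, this is less than $1$ for large $N$. So with positive probability $E$ is opposite to every $hK_t$.
\end{proof}

\section{High transitivity from the boundary action}\label{SecCriterion}

\subsection{Extending a Schottky system}

Call $\xi\in Z$ \textbf{generic} if it is opposite to $f\xi$ for all $f\in\Gamma\setminus\{1\}$. By (d), the generic points form a dense $G_\delta$ subset of $Z$.

\begin{proposition}\label{PropExtend}
Let $S$ be a Schottky system, let $H=\langle S\rangle$, and let $F\subseteq\Gamma\setminus H$ be finite. Let $a_1,\dots,a_k,b_1,\dots,b_k\in\Gamma$ be such that the cosets $Ha_i$ are distinct and the cosets $Hb_i$ are distinct. Then there is $g\in\Gamma$ such that the alphabet $S'$ obtained by adding the letters $(a_igb_i\inv)^{\pm1}$ carries a Schottky system, and $\langle S'\rangle\cap F=\emptyset$.
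\end{proposition}

\begin{proof}
By Proposition~\ref{PropDense} and the Baire category theorem, there is a generic point $\xi_+$ with $a_i\xi_+\in\Omega$ for all $i$. Using Lemma~\ref{LemTest} as well, we find a generic point $\xi_-$ which is opposite to the orbit $\Gamma\xi_+$ and has $b_i\xi_-\in\Omega$ for all $i$.

Let $T=\{u_1^{\pm1},\dots,u_k^{\pm1}\}$ be a set of new letters, and put $p(u_i)=a_i\xi_+$ and $p(u_i\inv)=b_i\xi_-$. By the hypothesis on the cosets, the points $hp(v)$, indexed by $(h,v)\in H\times T$, are pairwise opposite.

We claim that there are compact neighbourhoods $U_v\subseteq\Omega$ of the points $p(v)$ such that, for each $u\in T$, the set
\[
D_u=\overline{\bigcup\big\{hU_v:(h,v)\in H\times T,\ (h,v)\ne(1,u\inv)\big\}}
\]
is opposite to $p(u\inv)$. Start with any compact neighbourhoods in $\Omega$. Some compact neighbourhood of $K$ is opposite to all the points $p(u)$. By Lemma~\ref{LemDynamics}(1), it contains $hU_v$ for all but finitely many $(h,v)$. Shrinking the sets $U_v$ takes care of the remaining pairs, and proves the claim.

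Let $\lambda'$ and $C'$ be given by Lemma~\ref{LemDynamics}(2) for $Q=\bigcup_vU_v$. By (b), there is a sequence with $g_no\to\xi_+$ and $g_n\inv o\to\xi_-$. Let the letter $u_i$ represent $a_ig_nb_i\inv$. Then $uo\to p(u)$ as $n\to\infty$, for every $u\in T$. By Lemma~\ref{LemContract}, for large $n$ and all $u\in T$,
\begin{equation}\label{EqNew}
uD_u\subseteq U_u,\qquad \sigma(u,\cdot)\ge\lambda'|u|+C'\ \text{ on }D_u.
\end{equation}
For large $n$, condition \ref{S3} holds for $S'=S\sqcup T$.

Put $K'_u=U_u$ for $u\in T$. For $s\in S$, let $K'_s$ be the closure of the union of the sets $hU_v$, where $v\in T$ and $h$ is a reduced word in $S$ beginning with $s$. Then $sK'_t\subseteq K'_s$ for all $s,t\in S'$ with $t\ne s\inv$. This follows from the definition if $s\in S$, and from \eqref{EqNew} if $s\in T$.

To check \ref{S2}, let $wt$ be a reduced word in $S'$ and let $\xi\in K'_t$. Write
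\[
w=h_0v_1h_1\cdots v_mh_m,
\]
where $v_j\in T$ and the $h_j$ are possibly empty words in $S$. By continuity we may assume that $\xi\in h'U_v$, where $h'$ is a word in $S$, $v\in T$, and $h'v$ is reduced and begins with $t$. Apply the factors of $w$ to $\xi$ from right to left. Since $wh'v$ is reduced, each $v_j$ is applied to a point of $D_{v_j}$ and sends it into $U_{v_j}$. So each $v_j$ contributes at least $\lambda'|v_j|+C'$ to $\sigma(w,\xi)$, and each $h_j$ contributes at least $\lambda'\|h_j\|-C'$. Hence
\[
\sigma(w,\xi)\ge\lambda'\|w\|-C'.
\]
By Remark~\ref{RemInclusion}, $S'$ carries a Schottky system.

Finally, every $w\in\langle S'\rangle\setminus H$ has $|w|\ge\lambda'\min_{u\in T}|u|-C'$. For large $n$ this exceeds $|f|$ for all $f\in F$. We take $g=g_n$ for such an $n$.
\end{proof}

\begin{lemma}\label{LemFaithful}
Let $S$ be a Schottky system, let $H=\langle S\rangle$, and let $F\subseteq\Gamma\setminus\{1\}$ be finite. Then $gFg\inv\cap H=\emptyset$ for some $g\in\Gamma$.
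\end{lemma}

\begin{proof}
Take $\xi\in\Omega$, a point $\zeta\in\Omega$ opposite to $\Gamma\xi$, and a generic point $\eta$. By Lemma~\ref{LemDynamics}(1), $\overline{H\zeta}\subseteq H\zeta\cup K$, so $\xi\notin\overline{H\zeta}$.

Choose a sequence with $g_no\to\xi$ and $g_n\inv o\to\eta$, and let $f\in F$. By Lemma~\ref{LemContract}, $fg_n\inv\zeta$ tends to $f\eta$, which is opposite to $\eta$. By the same lemma, $g_nfg_n\inv\zeta\to\xi$. Thus $g_nfg_n\inv\notin H$ for large $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmCriterion}}

Enumerate in one list all pairs of finite tuples $(a_i),(b_i)$ of equal length in $\Gamma$, and all finite subsets of $\Gamma\setminus\{1\}$. We construct increasing sequences of Schottky alphabets $S_n$ and of finite sets $F_n$, with $F_n$ disjoint from $H_n=\langle S_n\rangle$. Start with $S_0=F_0=\emptyset$, and treat the $n$-th item of the list as follows.
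\begin{itemize}
\item If it is a pair of tuples satisfying the hypothesis of Proposition~\ref{PropExtend} for $H_n$, apply that proposition with $F=F_n$ to obtain $S_{n+1}$. For any other pair, put $S_{n+1}=S_n$. In both cases put $F_{n+1}=F_n$.
\item If it is a finite set $F$, put $S_{n+1}=S_n$ and $F_{n+1}=F_n\cup gFg\inv$, with $g$ given by Lemma~\ref{LemFaithful}.
\end{itemize}

The group $H=\bigcup_nH_n$ is free, because the bases of the $H_n$ can be chosen nested. It is disjoint from every $F_n$. Let $\Gamma$ act on $H\backslash\Gamma$ by right multiplication.

For each finite $F\subseteq\Gamma\setminus\{1\}$ there is $g$ with $gFg\inv\cap H=\emptyset$, which means that every element of $F$ moves $Hg$. Since $\Gamma$ is infinite by (b), the action is highly faithful \cite[Corollary 2.6]{FLMS}. In particular $H\backslash\Gamma$ is infinite.

Let $(Ha_i)$ and $(Hb_i)$ be two $k$-tuples of distinct cosets. The corresponding cosets of $H_n$ were distinct when this pair was treated. So there is $g$ with $a_igb_i\inv\in H$, that is, $Ha_ig=Hb_i$, for all $i$. \qed

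\section{Opposition for root points}\label{SecOpposition}

In this section $X$ is a higher rank space, $\Delta=\partial X$, and $Z$ is the set of root points. Distances and geodesics in $\Delta$ refer to $\angle$. Convergence, openness and density refer to the cone topology.

We normalize $\Phi$ so that long roots have squared length $2$. Then
\begin{equation}\label{EqRoots}
\ip\alpha\beta\in\{-1,0,1\}\quad\text{if $\beta$ is a long root and $\alpha\in\Phi\setminus\{\pm\beta\}$}.
\end{equation}
In particular, the distance between two root points is $0$, $\pi/3$, $\pi/2$, $2\pi/3$ or $\pi$. Our goal is the following statement.

\begin{theorem}\label{ThmOpposition}
If $f$ is a hyperbolic isometry of $X$, then the points $\xi\in Z$ which are opposite to $f\xi$ are dense in $Z$.
\end{theorem}

\subsection{Perturbations and lines}

\begin{lemma}\label{LemPerturb}
\begin{enumerate}[label=(\arabic*)]
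\item The chambers opposite to finitely many given chambers are dense. The same holds among the chambers containing a vertex $x$, for opposition in the link of $x$.
\item Let $x$ be a vertex and let $\xi\in Z$, with $0<\angle(x,\xi)<\pi$. Let $v_1,\dots,v_k$ be directions at $x$ whose type in the link is opposite to that of the direction to $\xi$. Then every neighbourhood of $\xi$ in $Z$ contains a point $\xi'$ such that $\angle(x,\xi')=\angle(x,\xi)$ and the direction from $x$ to $\xi'$ is opposite to every $v_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a chamber $c$ is not opposite to one of the given chambers. Then $c$ is the projection of that chamber on some panel of $c$. Replace $c$ by a nearby chamber containing this panel which is the projection of none of the given chambers. The sum of the gallery distances to the given chambers increases, so the process ends after a bounded number of steps. The same argument works in a link.

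(2) Put $t=\angle(x,\xi)$, and extend $[x,\xi]$ to a geodesic $\gamma$ of length $\pi$, ending at $\hat x$. Some chamber $c$ contains $\gamma([0,\varepsilon])$, with $0<\varepsilon<t$. By (1), there are chambers $c_n\to c$ containing $x$ which are opposite, in the link, to chambers containing the $v_j$.

Let $\gamma_n$ be the geodesic from $x$ to $\hat x$ which starts in $c_n$ with a direction of the same type as that of $\gamma$. This direction is opposite to every $v_j$. Moreover $\gamma_n(t)\in Z$ and $\gamma_n(\varepsilon)\to\gamma(\varepsilon)$. By lower semicontinuity, any accumulation point of $\gamma_n(t)$ is within $t-\varepsilon$ of $\gamma(\varepsilon)$ and within $\pi-t$ of $\hat x$. So it is $\xi$.
\end{proof}

Fix a type of points, and a panel containing no point of this type. The points of this type in the chambers containing the panel form a \textbf{line} $\ell$. Lines have no isolated points.

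Let $\eta\in\Delta$, and take an apartment containing $\eta$ and the panel. It contains two points $\xi$ and $s\xi$ of $\ell$, where $s$ is the reflection in the wall of the panel. Retracting onto this apartment from a chamber containing $\eta$, we see that
\begin{equation}\label{EqLine}
\max_{p\in\ell}\angle(p,\eta)=\max\{\angle(\xi,\eta),\angle(s\xi,\eta)\},
\end{equation}
and that this maximum is attained at all points of $\ell$ except at most one.

\begin{lemma}\label{LemSymmetry}
Let $f$ be an isometry of $X$, let $\ell$ be a line and let $\xi\in\ell$. Suppose that $\angle(p,fp)\le\angle(\xi,f\xi)$ for infinitely many $p\in\ell$. Then
\[
\max_{p\in\ell}\angle(p,f\xi)=\max_{p\in\ell}\angle(p,f\inv\xi).
\]
\end{lemma}

\begin{proof}
We show that both sides equal $D=\max_{p,q\in\ell}\angle(p,fq)$. The hypothesis and $D$ do not change when $f$ is replaced by $f\inv$, so it suffices to treat the left side.

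Suppose that $\angle(p,f\xi)<D$ for all $p\in\ell$. Take $p\ne\xi$ with $\angle(p,fp)\le\angle(\xi,f\xi)<D$. The function $q\mapsto\angle(p,fq)=\angle(f\inv p,q)$ is smaller than $D$ at $\xi$ and at $p$, hence on all of $\ell$. There are at least two such points $p$. So for each $q\in\ell$, the function $\angle(\cdot,fq)$ is smaller than $D$ at two points, hence on all of $\ell$. This contradicts the definition of $D$.
\end{proof}

\subsection{Fixed midpoints}

\begin{proposition}\label{PropMidpoint}
Let $f$ be an isometry of $X$, and let $U\subseteq Z$ be an open set on which $\angle(\xi,f\xi)$ has a constant value $\rho<\pi$. Then $f$ fixes the midpoint of $[\xi,f\xi]$ for every $\xi\in U$.
\end{proposition}

\begin{proof}
We may assume that $\rho>0$. Fix $\xi\in U$, and let $x$ be the midpoint of $[\xi,f\xi]$. Then $f\inv x$ is the midpoint of $[\xi,f\inv\xi]$.

\medskip\noindent\emph{Step 1: the geodesics $[\xi,f\xi]$ and $[\xi,f\inv\xi]$ have the same initial direction.}

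Take an apartment $A$ containing initial segments of both geodesics. Identify $Z\cap A$ with the set of long roots, and call $\theta$ the root corresponding to $\xi$. Continue the two initial segments in $A$ up to length $\rho$, and call their endpoints $\beta_+$ and $\beta_-$.

Let $c$ be a chamber of $A$ containing $\xi$. The retraction onto $A$ centred at $c$ is an isometry on any apartment containing $c$ and $f^{\pm1}\xi$, and it fixes the initial segments. So it sends $f^{\pm1}\xi$ to $\beta_\pm$. In particular $\beta_\pm$ are long roots. We must show that $\beta_+=\beta_-$.

Let $\Psi$ be the set of roots which are simple for some chamber containing $\theta$ and are not orthogonal to $\theta$. By \eqref{EqRoots}, each $\alpha\in\Psi$ has $\ip\alpha\theta=1$. The corresponding panel defines a line through $\xi$, to which Lemma~\ref{LemSymmetry} applies. Since $s_\alpha\theta$ is $\theta$ minus a positive multiple of $\alpha$, formula \eqref{EqLine} gives
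\begin{equation}\label{EqPositive}
\max\{0,\ip\alpha{\beta_+}\}=\max\{0,\ip\alpha{\beta_-}\}\quad\text{for all }\alpha\in\Psi.
\end{equation}

We need two facts about a long root $\beta\ne-\theta$:
\begin{enumerate}[label=(\roman*)]
\item $\ip\alpha\beta>0$ for some $\alpha\in\Psi$;
\item if $\ip\beta\theta=1$, then $\beta\in\Psi$.
\end{enumerate}
To prove them, choose a chamber containing $\theta$ such that $\beta$ is non-positive on all the simple roots orthogonal to $\theta$. The only antidominant long root is $-\theta$, so $\ip\alpha\beta>0$ for some simple root $\alpha$. This root lies in $\Psi$, which gives (i). Suppose now that $\ip\beta\theta=1$ and $\beta\neq\alpha$. Then $\beta-\alpha$ is a positive root orthogonal to $\theta$, hence a sum of simple roots orthogonal to $\theta$. But $\ip{\beta-\alpha}\beta=1$, contrary to the choice of the chamber. This gives (ii).

We now show that $\ip{\beta_+}{\beta_-}=2$ in each of the three cases.
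\begin{itemize}
\item If $\rho=\pi/3$, apply \eqref{EqPositive} to $\alpha=\beta_+$, which lies in $\Psi$ by (ii).
\item If $\rho=2\pi/3$, then $\alpha=\theta+\beta_+$ lies in $\Psi$ by (ii), and $\ip\alpha{\beta_+}=1$. Hence $1=\ip\alpha{\beta_-}=-1+\ip{\beta_+}{\beta_-}$.
\item If $\rho=\pi/2$, use (i) to find $\alpha\in\Psi$ with $\ip\alpha{\beta_+}=1$. The automorphism $-s_\theta s_{\beta_+}$ of $\Phi$ fixes $\theta$, so it preserves $\Psi$. It sends $\alpha$ to $\alpha'=\theta+\beta_+-\alpha$, which also has $\ip{\alpha'}{\beta_+}=1$. Hence $2=\ip{\alpha+\alpha'}{\beta_-}=\ip{\beta_+}{\beta_-}$.
\end{itemize}
Thus $\beta_+=\beta_-$, and we call this root $\beta$.

\medskip\noindent\emph{Step 2: the case $\rho\le\pi/2$.}

The two geodesics coincide as long as they stay in the smallest closed simplex containing their common initial segment. They leave it only when $[\theta,\beta]$ crosses the wall of a root $\alpha$ with $\ip\alpha\theta>0>\ip\alpha\beta$. If $\rho\le\pi/2$, these two products are $1$ and $-1$ by \eqref{EqRoots}, so any such crossing is at the midpoint. Hence $x=f\inv x$.

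\medskip\noindent\emph{Step 3: the case $\rho=2\pi/3$, when $\Phi$ is not of type $A$.}

Now $x$ has the type of $\theta+\beta$, so $x\in Z$. The first crossing occurs for $\alpha=-\beta$, in the direction of $2\theta+\beta$, which is at distance $\pi/6$ from $\theta$. Hence $\angle(x,f\inv x)\le\pi/3$. Suppose that $fx\ne x$. Then $\angle(x,f^{\pm1}x)=\pi/3$.

Outside type $A$, exactly one simple root is not orthogonal to the highest root. So root points are vertices, and $\Psi$ is a single orbit under the stabilizer of $\theta$ in the Weyl group. By (ii), all directions from $x$ to root points at distance $\pi/3$ have the same type. This type is self-opposite, since the directions to $\xi$ and $f\xi$ are opposite.

Lemma~\ref{LemPerturb}(2) therefore gives $\xi'\in U$, at distance $\pi/3$ from $x$, whose direction at $x$ is opposite to those of both $fx$ and $f\inv x$. The path through $\xi',x,fx,f\xi'$ is then a local geodesic of length $\pi$. So $\angle(\xi',f\xi')=\pi$, contradicting $\xi'\in U$.

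\medskip\noindent\emph{Step 4: the case $\rho=2\pi/3$, when $\Phi$ is of type $A$.}

Here $\Delta$ is the flag complex of a projective space, and root points are incident pairs $(p,P)$ of a point and a hyperplane. Two pairs $(p,P)$ and $(p',P')$ are at distance $2\pi/3$ when exactly one of the relations $p\in P'$ and $p'\in P$ holds. If it is the first, the midpoint is $(p,P')$.

Write $\xi=(p,P)$ and $f^{\pm1}\xi=(p_\pm,P_\pm)$. After dualizing if necessary, $\beta_+=\beta_-$ gives $p\in P_\pm$ and $p_\pm\notin P$ for both signs. If $f$ were a collineation, then $p\in P_+=fP$ would give $p_-=f\inv p\in P$. So $f$ is a duality, and
\[
x=(p,fp),\qquad f\inv x=(p,f\inv p).
\]

Every point $q$ near $p$ lies in a pair $(q,P')$ near $\xi$: join $q$ to a fixed hyperplane of $P$ not containing $p$. The condition $fP'\notin P'$ is open, and $(q,P')\in U$, so $q\in fq$. We can thus apply Lemma~\ref{LemSymmetry}, for the type of the projective points, to any projective line $\ell$ through $p$. It says that $\ell\subseteq fp$ if and only if $\ell\subseteq f\inv p$. Hence $fp=f\inv p$, and $x=f\inv x$.
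\end{proof}

\subsection{Proof of Theorem~\ref{ThmOpposition}}

Given opposite points $\eta_+,\eta_-\in\Delta$ of any type, put
\[
\Sigma=\{x\in\Delta:\angle(\eta_+,x)+\angle(x,\eta_-)=\pi\}.
\]
This set is closed by lower semicontinuity. It is the union of the apartments containing $\eta_+$ and $\eta_-$.

\begin{lemma}\label{LemFar}
The root points at distance more than $\pi/3$ from every point of $\Sigma$ are dense in $Z$.
\end{lemma}

\begin{proof}
\emph{Rank $2$.} Here $\Delta$ is a graph of girth $2\pi$ whose edges have length $\pi/n$, with $n\in\{3,4,6\}$. Root points are midpoints of edges if $n=3$, and vertices otherwise.

Let $B_\pm$ be the set of root points within $\pi/3$ of some $y\in\Sigma$ with $\angle(\eta_\pm,y)\le\pi/2$. These two sets are closed, and it suffices to show that each has empty interior. We treat $B_+$. If $\xi\in B_+$, then $[\eta_+,y]\cup[y,\xi]$ has length less than $\pi$, so $[\eta_+,\xi]$ is obtained from it by removing backtracking. In particular $[\eta_+,\xi]$ contains a point of $\Sigma$ within $\pi/3$ of $\xi$.

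Suppose that $B_+$ has an interior point $\xi$. By Lemma~\ref{LemPerturb}(1), we may assume that $\xi$ and $\eta_+$ lie in opposite chambers. Then $\angle(\eta_+,\xi)$ is at least $5\pi/6$ if $n=3$, and at least $\pi-\pi/n$ otherwise. So the first vertex $x\ne\eta_+$ of $[\eta_+,\xi]$ satisfies $\angle(x,\xi)\ge\pi/2$.

At most two edges at $x$ lie in $\Sigma$, namely those leading to $\eta_+$ and $\eta_-$. By Lemma~\ref{LemPerturb}(2), there is $\xi'\in B_+$ at the same distance from $x$ such that $[x,\xi']$ starts with neither of these edges. The geodesic $[\eta_+,\xi']$ then leaves $\Sigma$ at $x$. It does not return, because $\Sigma$ contains the geodesics from $\eta_+$ to its points. This contradicts $\xi'\in B_+$.

\medskip\emph{Rank at least $3$.} We use \ref{FAlg}. Let $A$ be an apartment containing $\eta_\pm$. Let $\mu$ be a cocharacter of the corresponding maximal split torus which points into the open simplex containing $\eta_+$. The stabilizers of $\eta_\pm$ are opposite parabolic subgroups, and their intersection is the centralizer of $\mu$. So the maximal split torus of any apartment containing $\eta_\pm$ centralizes $\mu$, and hence contains its image. Fix $t\in\K$ with $|t|>1$. The element $a=\mu(t)$ then fixes $\Sigma$ pointwise.

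The long roots span, so there is $\xi\in Z\cap A$ which is not orthogonal to $\mu$. Let $\hat\xi$ be its antipode in $A$. Let $U_+$ and $U_-$ be the root groups fixing the half-apartments of $A$ centred at $\xi$ and $\hat\xi$. Every $u\in U_+\setminus\{1\}$ lies in $U_-wU_-$ for some $w$ acting on $A$ as the reflection which exchanges $\xi$ and $\hat\xi$. Consequently $u\hat\xi$ is opposite to $\hat\xi$.

Fix such a $u$. Conjugation by $a$ or by $a\inv$ contracts $U_+$, so $u\inv aua\inv$ is again a non-trivial element of $U_+$. It follows that $\zeta=u\hat\xi$ is opposite to $a\zeta$.

For $g\in\mathbf G(\K)$, the points $g\zeta$ and $ag\zeta$ are opposite exactly when $g\inv ag$ lies in the open double coset of the parabolic subgroup fixing $\zeta$. This condition on $g$ is Zariski open and holds at $g=1$. Since $\mathbf G$ is smooth and connected, it holds on a dense subset of $\mathbf G(\K)$ for the topology given by $\K$. As $Z=\mathbf G(\K)\zeta$, the root points $\zeta'$ opposite to $a\zeta'$ are dense. Each of them is at distance at least $\pi/2$ from every fixed point of $a$, and so from $\Sigma$.
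\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmOpposition}]
Let $\eta_\pm$ be the endpoints of an axis of $f$, and define $\Sigma$ as above. If $f$ fixes $x\in\Delta$, then $b_x\circ f-b_x$ is constant. The convex function $b_x$ is therefore affine on the axis. Comparing its slopes at the two ends gives $\cos\angle(x,\eta_+)=-\cos\angle(x,\eta_-)$, so $x\in\Sigma$.

Suppose that $\angle(\xi,f\xi)<\pi$ on a non-empty open subset of $Z$. This function is lower semicontinuous and takes finitely many values. So it attains its maximum $\rho\le2\pi/3$ over that subset on an open set $U$. By Proposition~\ref{PropMidpoint}, every point of $U$ is within $\pi/3$ of a fixed point of $f$, and hence of $\Sigma$. This contradicts Lemma~\ref{LemFar}.
\end{proof}

\section{Highly transitive actions of CAT(0) groups}\label{SecProofs}

\subsection{Proofs of Theorems~\ref{ThmMain} and~\ref{ThmLattices}}

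\begin{lemma}\label{LemABC}
Let $\Gamma$ act geometrically on a higher rank space. Then the set $Z$ of root points satisfies conditions (a), (b) and (c) of Theorem~\ref{ThmCriterion}.
\end{lemma}

\begin{proof}
Condition (a) follows from \eqref{EqRoots}. Condition (c) follows from Lemma~\ref{LemPerturb}(1), since the root points of opposite chambers are opposite.

If a subgroup of $\Gamma$ acts cocompactly on a flat, it induces a lattice of translations, so the two ends of any line in that flat are dual. Any two opposite points are the ends of a line in a maximal flat, and duality is a closed relation. By \ref{FFlats}, opposite points are therefore dual. Together with (c), this is enough to apply Lemma~\ref{LemDual}, which gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmLattices}]
In a geometric action, every element of infinite order is hyperbolic \cite[II.6.10]{BH}. So Theorem~\ref{ThmOpposition} gives condition (d). By Lemma~\ref{LemABC}, Theorem~\ref{ThmCriterion} applies.
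\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Suppose that $\Gamma$ is not cyclic. Being torsion-free, it is not virtually cyclic. If it contains a rank one isometry, then it is acylindrically hyperbolic \cite{Si,Os}, and hence highly transitive by \cite[Theorem 1.2]{HO}.

Otherwise, by rank rigidity, the space is an irreducible symmetric space of non-compact type or an irreducible Euclidean building, of rank at least $2$. In the second case it is locally compact and has a cocompact isometry group, so its canonical structure is simplicial, thick and locally finite (see \cite[Section 4.9]{KL}). In both cases Theorem~\ref{ThmLattices} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmChar}}

The implication (2)$\Rightarrow$(1) is clear, and (1)$\Rightarrow$(3) follows from \cite[Proposition A.1]{LBMB}, since $\Gamma$ is torsion-free.

For (3)$\Rightarrow$(4), let $a,b\ne1$ lie in two commuting normal subgroups of a finite index subgroup $\Gamma_1$. Choose $m\ge1$ such that all $m$-th powers lie in $\Gamma_1$. Then $[x^max^{-m},b]$ is a mixed identity.

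It remains to prove (4)$\Rightarrow$(2). Condition (4) excludes $\mathbb Z$, so the irreducible case is Theorem~\ref{ThmMain}. In the other case, write
\[
X=\R^d\times X_1\times\dots\times X_k,
\]
where the $X_i$ are irreducible, Gromov hyperbolic and not lines. Isometries respect this decomposition, up to permuting the $X_i$ \cite{CM}. Let $\Gamma_0$ be the finite index normal subgroup which preserves each factor.

We will use the following classical observation twice. Let $\Gamma_1\le\Gamma$ have finite index, and let a finite set $F\subseteq\Gamma$ fix $\xi\in\partial X$. Choose $g_n\in\Gamma_1$ such that $g_no$ tends to $\xi$ at bounded distance from a ray. Then $|g_n\inv fg_n|$ is bounded for $f\in F$. After passing to a subsequence,
\begin{equation}\label{EqPigeon}
g_n\inv fg_n=g_1\inv fg_1\quad\text{for all $n$ and all $f\in F$}.
\end{equation}

\medskip\noindent\emph{Step 1: $\Gamma_0$ has no finite orbit in any $\partial X_i$.}

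Otherwise a finite index subgroup $\Gamma_1$ fixes a point of $\partial X$. Apply \eqref{EqPigeon} to a finite generating set of $\Gamma_1$. The elements $g_ng_1\inv$ are central in $\Gamma_1$, and non-trivial for large $n$. This contradicts (4).

In particular each $\partial X_i$ is infinite.

\medskip\noindent\emph{Step 2: $\Gamma_0$ acts faithfully on some $\partial X_i$.}

Let $N_i$ be the kernel of the action on $\partial X_i$. By cocompactness, every point of $X_i$ is within bounded distance of a centre of an ideal triangle. So an element of $N_i$ has bounded displacement on $X_i$. This displacement is constant, by convexity and geodesic completeness. It is zero, because $X_i$ does not split off a line. Thus $N_i$ acts trivially on $X_i$.

Consequently $N=\Gamma_0\cap N_1\cap\dots\cap N_k$ acts properly on $\R^d$, so it is finitely generated and virtually abelian. If it were non-trivial, it would have a non-trivial characteristic abelian subgroup, contrary to (4). So $N=1$, and in particular $k\ge1$. By (4), two non-trivial normal subgroups of $\Gamma_0$ intersect non-trivially. Hence some $N_i$ is trivial.

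Renumber the factors so that $N_1=1$ and the $\Gamma$-orbit of the factor $X_1$ is $\{X_1,\dots,X_l\}$. Then $N_i=1$ for all $i\le l$.

\medskip\noindent\emph{Step 3: if $i\le l$ and $f\in\Gamma\setminus\{1\}$ preserves $X_i$, then its fixed set in $\partial X_i$ has empty interior.}

Replacing $f$ by a power, we may assume that $f\in\Gamma_0$. Suppose that $f$ fixes pointwise a neighbourhood $O$ of $\xi$ in $\partial X_i$. Take $g_n\in\Gamma_0$ as in \eqref{EqPigeon}, for $F=\{f\}$. Distinct points of $\partial X_i$ are opposite. So by Lemma~\ref{LemContract}, along a subsequence, $g_n\zeta$ eventually lies in $O$ for all $\zeta\in\partial X_i$ but at most one. Then $g_1\inv fg_1$ fixes all these points, and hence all of $\partial X_i$. This contradicts $N_i=1$.

\medskip\noindent\emph{Step 4: Theorem~\ref{ThmCriterion} applies to the action of $\Gamma$ on $Y=X_1\times\dots\times X_l$.}

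Let $Z\subseteq\partial Y$ consist of the ends of the rays having the same speed in all factors. It is closed and invariant, and it is homeomorphic to $\partial X_1\times\dots\times\partial X_l$. If two of its points differ in exactly $j$ coordinates, the cosine of their angle is $1-2j/l$. This gives (a). It also shows that opposite means different in every coordinate, and (c) follows.

Given $\xi\in Z$, choose $g_n\in\Gamma_0$ such that $g_no$ tends to $\xi$ at bounded distance from a ray of $Y$. The displacements of $g_n$ in the various factors differ by a bounded amount. So a subsequence of $g_n\inv o$ converges to some $\eta\in Z$, which is dual to $\xi$.

Let $\zeta\in Z$. By Step 1, the set of $\gamma\in\Gamma_0$ with $\gamma\zeta_i=\eta_i$ is empty or a coset of a subgroup of infinite index. By B.~H.~Neumann's lemma, these $l$ sets do not cover $\Gamma_0$. So some $\gamma\zeta$ is opposite to $\eta$. Lemma~\ref{LemDual} gives (b), and shows that $\Gamma_0$ acts minimally on $Z$. In particular the infinite spaces $\partial X_i$ have no isolated points.

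Finally, let $f\ne1$ send the factor $X_i$ to $X_j$. The open condition $f\xi_i\ne\xi_j$ is dense in $Z$. This follows from Step 3 if $i=j$, and from the absence of isolated points otherwise. Intersecting over $i$ gives (d). \qed

\section{Examples and applications}\label{SecExamples}

\subsection{Buildings of type $\tilde A_2$}

\begin{proof}[Proof of Corollary~\ref{CorA2}]
By Lemma~\ref{LemABC}, it suffices to check (d) for every non-trivial isometry $f$. Root points are the flags $(p,\ell)$ of the projective plane at infinity. Suppose that no flag in some non-empty open set is opposite to its image. As in Step 4 of Proposition~\ref{PropMidpoint}, an open set of flags projects onto an open set of points.

Assume first that $f$ is a collineation. Then one of the closed conditions $fp\in\ell$ and $f\inv p\in\ell$ holds on a non-empty open set of flags. Varying $\ell$, we see that $f$ fixes every point of a non-empty open set $O$. A line meeting $O$ contains two points of $O$, so it is fixed. Every point lies on two such lines. So $f$ acts trivially on $\partial X$, and hence on $X$, a contradiction.

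Assume now that $f$ is a duality. After dualizing if necessary, $p\in fp$ for all $p$ in a non-empty open set $O$. Lemma~\ref{LemSymmetry} gives $fp=f\inv p$ for $p\in O$. Take $q\in O$ on the line $fp$, with $q\ne p$. The line $fq$ contains $q$ and $f^2p=p$. So $fq=fp$, which is absurd.
\end{proof}

\subsection{Simple Kazhdan groups}

Titz Mite and Witzel \cite{TW} constructed five finite complexes covered by exotic buildings of type $\tilde C_2$. Using the normal subgroup theorem of L\'ecureux and Witzel \cite{LW}, they showed that the fundamental groups have simple subgroups of finite index. These simple groups are torsion-free and finitely presented, and they have property (T). In particular they fix a point whenever they act on a tree, and they have no non-trivial finite-dimensional linear representation.

By Theorem~\ref{ThmLattices}, each such group $\Gamma$ is highly transitive. Moreover, it has a free maximal subgroup $H$ such that $\Gamma=H\sqcup HgH$ for every $g\notin H$.

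\subsection{Non-positively curved $2$-complexes}\label{SecComplexes}

\begin{proposition}
The four conditions of Theorem~\ref{ThmChar} are equivalent for every non-trivial torsion-free group acting geometrically on a geodesically complete CAT(0) space with no $3$-flat. In particular, they are equivalent for every non-trivial fundamental group of a finite non-positively curved piecewise Euclidean $2$-complex.
\end{proposition}

\begin{proof}
Suppose that the space is reducible. Each irreducible factor contains a line, so no factor contains a flat plane. By the flat plane theorem \cite[III.H.1.5]{BH}, the factors are Gromov hyperbolic, and Theorem~\ref{ThmChar} applies.

Given a $2$-complex, triangulate it and collapse free faces as long as possible. This does not change the fundamental group. Links are replaced by subgraphs, so the curvature remains non-positive. The universal cover of the resulting complex is geodesically complete \cite[II.5.10]{BH} and has no $3$-flat. The group acts freely and geometrically on it, and is therefore torsion-free.
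\end{proof}

\section{Torsion and the remaining hypotheses}\label{SecTorsion}

Theorems~\ref{ThmMain} and~\ref{ThmLattices} fail for groups with torsion. The example below uses a mixed identity of the kind studied by Tomanov \cite{To}.

\begin{proposition}
There is a group which acts geometrically on an irreducible symmetric space of rank $2$, has no non-trivial finite normal subgroup, and is not highly transitive.
\end{proposition}

\begin{proof}
Let $q=x_1^2+x_2^2+x_3^2+x_4^2-\sqrt2\,(x_5^2+x_6^2)$. The Galois conjugate of $q$ is positive definite, so $\Gamma=\mathrm O(q,\mathbb Z[\sqrt2])/\{\pm1\}$ is a cocompact lattice in $\mathrm{PO}(4,2)$. By the Borel density theorem, it has no non-trivial finite normal subgroup.

The group $\Gamma$ contains the reflection $r$ in the first basis vector, and the element
\[
J(x_1,\dots,x_6)=(-x_2,x_1,-x_4,x_3,-x_6,x_5).
\]
Every vector $v$ is orthogonal to $Jv$. So when $q(v)\ne0$, the reflections in $v$ and $Jv$ commute. Hence $[xrx\inv,Jxrx\inv J\inv]$ is a mixed identity of $\Gamma$. Since $\Gamma$ is virtually torsion-free, it contains no infinite alternating group. By \cite[Section 5]{HO}, it is not highly transitive.
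\end{proof}

Two cases are not settled here. The first is that of a product with an irreducible factor which is not Gromov hyperbolic. An element of infinite order may then be elliptic on a factor of higher rank, where Theorem~\ref{ThmOpposition} does not apply, and condition (a) can fail for a factor of rank one. The second is that of spaces which are not geodesically complete. A form of rank rigidity for these is proposed in \cite{RRI}, and Theorem~\ref{ThmCriterion} makes no completeness assumption, but we have not verified its hypotheses in that setting.

\begin{thebibliography}{99}
\small
\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: theory and applications}, Grad. Texts in Math. 248, Springer, 2008.
\bibitem{BCL} U. Bader, P.-E. Caprace and J. L\'ecureux, \emph{On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow}, J. Amer. Math. Soc. 32 (2019).
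\bibitem{BB} W. Ballmann and M. Brin, \emph{Orbihedra of nonpositive curvature}, Publ. Math. IH\'ES 82 (1995), 169--209.
\bibitem{Be} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).
\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{CM} P.-E. Caprace and N. Monod, \emph{Isometry groups of non-positively curved spaces: structure theory}, J. Topol. 2 (2009).
\bibitem{DKL} S. Dey, M. Kapovich and B. Leeb, \emph{A combination theorem for Anosov subgroups}, Math. Z. 293 (2019).
\bibitem{FLMS} P. Fima, F. Le Ma\^itre, S. Moon and Y. Stalder, \emph{A characterization of high transitivity for groups acting on trees}, Discrete Anal. 2022:8.
\bibitem{GGS} T. Gelander, Y. Glasner and G. So\u{\i}fer, \emph{Maximal subgroups of countable groups, a survey}, arXiv:1909.09361.
\bibitem{Hi} K. K. Hickin, \emph{Highly transitive Jordan representations of free products}, J. London Math. Soc. 46 (1992).
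\bibitem{HO} M. Hull and D. Osin, \emph{Transitivity degrees of countable groups and acylindrical hyperbolicity}, Israel J. Math. 216 (2016).
\bibitem{KLM} M. Kapovich, B. Leeb and J. Millson, \emph{Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. 81 (2009).
\bibitem{KL} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).
\bibitem{LLV} C. Le Bars, E. Leibtag and I. Vigdorovich, \emph{Selflessness, MIF and opposition in groups acting on exotic buildings}, arXiv:2609.17129.
\bibitem{LBMB} A. Le Boudec and N. Matte Bon, \emph{Triple transitivity and non-free actions in dimension one}, arXiv:1906.05744.
\bibitem{LW} J. L\'ecureux and S. Witzel, \emph{The Normal Subgroup Theorem for lattices on two-dimensional Euclidean buildings}, arXiv:2605.06163.
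\bibitem{MS} G. A. Margulis and G. A. So\u{\i}fer, \emph{Maximal subgroups of infinite index in finitely generated linear groups}, J. Algebra 69 (1981).
\bibitem{Mo} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Stud. 78, Princeton, 1973.
\bibitem{Os} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{PS} P. Papasoglu and E. Swenson, \emph{Boundaries and JSJ decompositions of CAT(0)-groups}, Geom. Funct. Anal. 19 (2009).
\bibitem{PTV} J. Parkinson, B. Temmermans and H. Van Maldeghem, \emph{The combinatorics of automorphisms and opposition in generalised polygons}, arXiv:1309.6190.
\bibitem{PV} J. Parkinson and H. Van Maldeghem, \emph{Opposition diagrams for automorphisms of large spherical buildings}, arXiv:1712.06094.
\bibitem{RRI} \emph{Rank rigidity at infinity}, preprint, arXiv:2612.35211.
\bibitem{RR} \emph{Rank rigidity for Hadamard spaces}, preprint, arXiv:2612.31289.
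\bibitem{Ry} E. Rybak, \emph{Boundary dynamics, triple transitivity, and mixed identities in weakly hyperbolic groups}, arXiv:2605.14159.
\bibitem{Si} A. Sisto, \emph{Contracting elements and random walks}, J. Reine Angew. Math. 742 (2018).
\bibitem{TW} T. Titz Mite and S. Witzel, \emph{Non-residually finite $\tilde C_2$-lattices}, arXiv:2509.05054.
\bibitem{To} G. M. Tomanov, \emph{Generalized group identities in linear groups}, Math. USSR-Sb. 51 (1985).
\bibitem{We} R. M. Weiss, \emph{The structure of affine buildings}, Ann. of Math. Stud. 168, Princeton, 2009.
\end{thebibliography}

\end{document}
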